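\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\term}[1]{\textbf{#1}}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introprop}[introtheorem]{Proposition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[theo]{Question}
\newtheorem{remark}[theo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\U}{\mathrm{T}^1}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\title[Birkhoff sections in higher dimensions]
{Birkhoff sections for Anosov Reeb flows\\ exist only in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Birkhoff and Fried, the geodesic flow of a closed negatively
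curved surface, and more generally every Anosov Reeb flow on a closed
3-manifold, has a Birkhoff section. We prove that in dimension at least five no
Anosov Reeb flow has one, even if the section may be immersed and its return
time may be unbounded. In particular, the geodesic flow of a closed negatively
curved manifold has a global hypersurface of section if and only if the
manifold is a surface. The obstruction lies on the boundary of the section,
which can never be a hyperbolic set. The same method rules out Birkhoff sections
with contact boundary for all closed non-positively curved manifolds of
dimension at least three.
\end{abstract}

\maketitle

\section*{Introduction}

We study when a Reeb flow in dimension larger than three can be reduced to the
first-return map on a hypersurface. All manifolds, maps and flows are smooth
unless stated otherwise.

Let $X$ be a non-vanishing vector field on a closed manifold $M$, with flow
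$(\varphi^t)_{t\in\RR}$. A \term{hypersurface of section} is an immersion
$\iota:S\to M$ of a non-empty compact manifold of dimension $\dim M-1$ such that
\begin{itemize}
\item the set $B=\iota(\partial S)$, called the \term{boundary} of the section,
is a closed embedded submanifold of codimension two (possibly empty), it is
tangent to $X$, and $\iota^{-1}(B)=\partial S$;
\item the restriction of $\iota$ to the interior of $S$ is transverse to $X$;
\item the forward orbit of every point of $M\setminus B$ meets $\iota(S)$.
\end{itemize}
It is a \term{Birkhoff section} if, for some $T>0$, every orbit segment of
length $T$ meets $\iota(S)$. One usually asks that the interior of $S$ be
embedded as well. We will not need this.

In dimension three such sections are abundant. Birkhoff constructed them for
geodesic flows of negatively curved surfaces \cite{Bir}, and Fried for all
transitive Anosov flows \cite{Fr83}. For hyperbolic surfaces, those bounded by
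the two lifts of a filling family of geodesics are classified in \cite{CD}.
Generic Reeb flows also have Birkhoff sections \cite{CM,CDHR}.

In higher dimensions, every cooriented contact structure on a closed manifold is
supported by an open book \cite{Gir}, so that some of its Reeb flows have a
hypersurface of section. Sections are also known for particular systems, notably
the spatial restricted three-body problem \cite{MvK}. This leaves the question
whether the theorems of Birkhoff and Fried extend to higher dimensions, for all
Anosov Reeb flows or at least for some of them. We answer it completely.

\begin{introtheorem}\label{T:Anosov}
An Anosov Reeb flow on a closed connected contact manifold $M$ of dimension at
least $3$ has a hypersurface of section if and only if $\dim M=3$.

In particular, the geodesic flow of a closed connected Riemannian manifold of
negative curvature has a hypersurface of section if and only if the manifold is
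a surface.
\end{introtheorem}

The reason is not a shortage of possible boundaries. If $N$ is a closed
hyperbolic manifold and $\Sigma\subset N$ is a closed embedded totally geodesic
hypersurface, then $\U\Sigma$ is an invariant submanifold of codimension two in
$\U N$. It is even the boundary of a hypersurface transverse to the flow, made
of the vectors based on $\Sigma$ that point to a given side, when $\Sigma$ is
two-sided.

We now state the more general result behind Theorem~\ref{T:Anosov} and a variant
in non-positive curvature. We then describe the obstruction they have in common,
and compare it with earlier work.

\subsection*{Hyperbolic boundaries.}
A compact invariant set $\Lambda$ is \term{hyperbolic} if there is a continuous
invariant splitting $TM|_\Lambda=\RR X\oplus E^s\oplus E^u$, where $E^s$ is
uniformly exponentially contracted in the future and $E^u$ in the past. The flow
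is Anosov when $M$ itself is hyperbolic. For our purpose, only the behaviour
along the boundary matters.

\begin{introtheorem}\label{T:Hyperbolic}
For a Reeb flow on a closed contact manifold of dimension at least $5$, the
boundary of a hypersurface of section is non-empty and is not a hyperbolic set.
\end{introtheorem}

\subsection*{Non-positive curvature.}
Let $\alpha$ be the contact form that defines the Reeb flow. A component of the
boundary is \term{contact} if $\alpha$ restricts to a contact form on it. This
holds for the binding of an open book adapted to $\alpha$ in the sense of
Giroux. For such boundaries, hyperbolicity can be weakened.

\begin{introtheorem}\label{T:Nonpositive}
Let $N$ be a closed Riemannian manifold of dimension at least $3$ and of
non-positive sectional curvature. Then its geodesic flow has no Birkhoff section
with a contact boundary component.
\end{introtheorem}

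This covers flat tori and locally symmetric spaces of higher rank. Unlike
Theorem~\ref{T:Anosov}, it assumes that the return time is bounded and that some
boundary component is contact. We do not know whether these assumptions can be
removed.

\subsection*{Rotation along the boundary.}
Let $B_0$ be a component of $B$. The flow acts linearly on the normal plane
bundle $\nu=TM|_{B_0}/TB_0$. We say that $B_0$ is \term{confined} if there are
two continuous line fields $L,L'\subset\nu$ such that
\[
D\varphi^t(L_x)\neq L'_{\varphi^t(x)}
\qquad\text{for all $x\in B_0$ and all $t\ge0$.}
\]
Two transverse invariant line fields provide an example.

\begin{introprop}\label{T:Rotation}
For a Reeb flow on a closed contact manifold of dimension at least $5$, no
contact component of the boundary of a Birkhoff section is confined.
\end{introprop}

The idea is as follows. Orbits close to $B_0$ must keep crossing the section, so
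they turn around $B_0$ relative to it. They cannot turn relative to $L$. Hence
the section twists relative to $L$ along every orbit of $B_0$. This twisting is
measured by a class in $\HH^1(B_0;\RR)$. In dimension three $B_0$ is a circle,
and there is no contradiction. In higher dimensions the average of a closed
$1$-form along a Reeb flow is zero, by Stokes' theorem.

The remaining work is to find a component that is both contact and confined. In
Theorem~\ref{T:Hyperbolic} neither property is assumed, and one must also allow
for unbounded return times.

\subsection*{Earlier work.}
The description of sections by cohomology classes that are positive on orbits
is due to Schwartzman \cite{Sch}. Its extension to sections with boundary, by
blowing up the boundary, is due to Fried \cite{Fr82} and Hryniewicz \cite{Hry}.
The twisting of a section relative to the stable direction is the quantity that
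Cossarini and Dehornoy examine along boundary orbits in dimension three
\cite[Section~3]{CD}. We use the same blow-up and the same quantity. That a Reeb
flow has no closed cross section is classical.

Invariant submanifolds of Anosov systems were studied by Ma\~n\'e \cite{Man} and
Zeghib \cite{Zeg}. We do not use their results, and prove directly what is
needed. The argument of Lemma~\ref{L:Closed} is the usual comparison of
invariant densities along stable manifolds, as in the work of Liv\v{s}ic and
Sinai. The monotone quadratic form of Section~\ref{S:Nonpositive} is also
classical, see \cite{Lew}.

\begin{remark}
Some assumption on the curvature is necessary. On a round sphere of any
dimension at least two, the unit vectors based on the equator and pointing
weakly north form a Birkhoff section with contact boundary.
\end{remark}

\begin{remark}
In Theorem~\ref{T:Anosov} one cannot replace Reeb flows by volume-preserving
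flows, even if suspensions are excluded. Tomter's Anosov flows \cite{Tom}
include examples that fiber, with toral fibers, over the geodesic flow of a
hyperbolic surface. The preimage of a Birkhoff section of the base is a Birkhoff
section.
\end{remark}

\begin{remark}
One cannot drop the first condition in the definition of a section either. Let
$N$ be a closed hyperbolic manifold tiled by copies of a compact Coxeter
polytope. Take each wall with each of its coorientations, and consider the unit
vectors based on the wall that point weakly to the positive side. They form a
compact immersed hypersurface of $\U N$ with invariant boundary and transverse
interior. It meets every orbit segment longer than the diameter of the polytope.
This is the direct analogue of the constructions in \cite{Bir,CD}. When
$\dim N=2$, the unit tangent bundles of two crossing walls are disjoint, and the
hypersurface can be desingularized. When $\dim N\ge3$ they intersect.
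\end{remark}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Rotation along the boundary and proof of
Proposition~\ref{T:Rotation}}\label{S:Rotation}

Throughout the paper $M$ is closed of dimension $2n+1$, with $n\ge2$ except
where dimension three is mentioned. We fix a contact form $\alpha$, its Reeb
field $X$, the contact structure $\xi=\ker\alpha$, and a hypersurface of section
$\iota:S\to M$ with boundary $B$. The letter $C$ denotes constants that may
change from line to line, but never depend on a point, a path or a time.

\subsection{The invariant form on the boundary}
Since $X$ is tangent to $B$, the bundle $F=TB\cap\xi$ is smooth and invariant,
has rank $2n-2$, and satisfies $TB=\RR X\oplus F$. The top-degree form
\[
\mu=\bigl(\alpha\wedge(d\alpha)^{n-1}\bigr)\big|_B
\]
is invariant under the flow. It is non-zero at $x$ exactly when $d\alpha$ is
non-degenerate on $F_x$. A component of $B$ is contact exactly when $\mu$
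vanishes nowhere on it.

\begin{lemma}\label{L:Stokes}
The boundary $B$ is non-empty, and $\mu$ is not identically zero.
\end{lemma}

\begin{proof}
We have $i_X(\alpha\wedge(d\alpha)^n)=(d\alpha)^n$. By transversality,
$\iota^*(d\alpha)^n$ is a volume form on the interior of $S$. Orient $S$ with
it. Then
\[
0<\int_S\iota^*(d\alpha)^n
=\int_{\partial S}\iota^*\bigl(\alpha\wedge(d\alpha)^{n-1}\bigr).\qedhere
\]
\end{proof}

The next lemma is the only place where the assumption $n\ge2$ is essential.

\begin{lemma}\label{L:Average}
Let $B_0$ be a contact component of $B$, oriented by $\mu$. For every closed
$1$-form $\beta$ on $B_0$, one has $\int_{B_0}\beta(X)\,\mu=0$.
\end{lemma}

\begin{proof}
The form $\beta\wedge\mu$ vanishes for degree reasons. Contracting it with $X$
gives
\[
\beta(X)\,\mu=\beta\wedge(d\alpha)^{n-1}
=-d\bigl(\beta\wedge\alpha\wedge(d\alpha)^{n-2}\bigr).\qedhere
\]
\end{proof}

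\subsection{Counting crossings on the blow-up}
Let $\wh M$ be the compact manifold obtained by replacing each point of $B$ by
the circle of rays in its normal plane. Its interior is $M\setminus B$, and we
denote its boundary by $Y$. As $X$ is tangent to $B$, it lifts to a vector field
$\wh X$ on $\wh M$ that is tangent to $Y$. On $Y$, the lifted flow
$\wh\varphi^t$ is the action of $D\varphi^t$ on normal rays.

The differential of $\iota$ sends $T\partial S$ onto $TB$, so an inward vector
along $\partial S$ determines a normal ray. Thus $\iota$ lifts to an immersion
$\wh\iota:S\to\wh M$ that sends $\partial S$ into $Y$ and is transverse to $Y$.
We coorient the interior of $S$ by $X$, and extend this coorientation to the
boundary.

For a path $\gamma$ in $M\setminus B$ whose endpoints are not on $\iota(S)$, let
$I(\gamma)$ be its algebraic intersection number with $\iota$. It depends only
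on the homotopy class of $\gamma$ in $M\setminus B$ with fixed endpoints. On
loops it defines a class in $\HH^1(M\setminus B;\RR)=\HH^1(\wh M;\RR)$. Fix a
closed $1$-form $\omega$ on $\wh M$ in this class, and set
\[
A_t(q)=\int_0^t\omega(\wh X)\bigl(\wh\varphi^s(q)\bigr)\,ds
\qquad(q\in\wh M,\ t\ge0).
\]

\begin{lemma}\label{L:Count}
The function $A_t$ has the following properties.
\begin{enumerate}
\item[(a)] One has $A_t(q)\ge-C$ for all $q\in\wh M$ and $t\ge0$.
\item[(b)] For every $q\in M\setminus B$, one has $A_t(q)\to+\infty$ as
$t\to+\infty$.
\item[(c)] If $\iota$ is a Birkhoff section with time bound $T$, then
$A_t(q)\ge t/T-C$ for all $q\in\wh M$ and $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $I(\gamma)-\int_\gamma\omega$ is additive and vanishes on loops.
Hence it equals $h(\gamma(1))-h(\gamma(0))$ for some function $h$ on
$M\setminus\iota(S)$.

Near any point of $\wh M$, including a point of $Y$, the image of $\wh\iota$
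consists of finitely many sheets, each of which is the zero set of a local
submersion. The algebraic intersection number of a path in a small ball or
half-ball with one sheet is $-1$, $0$ or $1$. So $h$ is bounded near each point
of $\wh M$, and by compactness it is bounded. Thus
\[
\Bigl|I(\gamma)-\int_\gamma\omega\Bigr|\le C .
\]

Along an orbit in $M\setminus B$ all crossings are positive, and crossing times
are isolated. So $A_t(q)$ differs by at most $C$ from the number of crossings
between times $0$ and $t$, counted with multiplicity. This number is
non-negative. It tends to infinity, because the forward orbit of every point
$\varphi^s(q)$ meets the section. For a Birkhoff section it is at least $t/T-1$.
This proves the three statements for $q\in M\setminus B$. For fixed $t$ the
function $A_t$ is continuous on $\wh M$, so (a) and (c) extend to $Y$.
\end{proof}

\subsection{Confined components}
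Let $B_0$ be a confined component, with line fields $L$ and $L'$. Taking $t=0$
in the definition shows that they are transverse. For $x\in B_0$, let
$\ell_+(x),\ell_-(x)\in Y$ be the two rays of $L_x$, in any order, and put
\[
R_t(x)=A_t(\ell_+(x))+A_t(\ell_-(x)).
\]

\begin{lemma}\label{L:Class}
There is a closed $1$-form $\beta$ on $B_0$ such that, for all $x\in B_0$ and
$t\ge0$,
\[
\Bigl|R_t(x)-\int_0^t\beta(X)(\varphi^s(x))\,ds\Bigr|\le C .
\]
\end{lemma}

\begin{proof}
The rays of $L$ form a double cover $Z\subset Y$ of $B_0$. A path $\gamma$ in
$B_0$ has two lifts $\gamma_\pm$ to $Z$. These are only continuous, but a closed
form can be integrated along a continuous path by means of local primitives. Set
\[
J(\gamma)=\int_{\gamma_+}\omega+\int_{\gamma_-}\omega .
\]
This quantity is additive and invariant under homotopies with fixed endpoints.
It therefore defines a class in $\HH^1(B_0;\RR)$. Let $\beta$ be a smooth closed
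form in this class. Then $J(\gamma)-\int_\gamma\beta$ is the increment along
$\gamma$ of a continuous function on $B_0$, and so it is bounded.

Now let $\gamma$ be the orbit segment of length $t$ issued from $x$, and let
$\gamma_\pm$ be the lift that starts at $\ell_\pm(x)$. The rays $\gamma_\pm(s)$
and $\wh\varphi^s(\ell_\pm(x))$ lie in the same fiber of $Y$ and coincide for
$s=0$. Neither of them is ever contained in $L'$. They therefore stay in the
same one of the two half-circles cut out by $L'$. The arcs joining them in this
half-circle form a homotopy, so $A_t(\ell_\pm(x))-\int_{\gamma_\pm}\omega$ is
the integral of $\omega$ over an arc in a single fiber. This is bounded by
compactness. Hence $|R_t(x)-J(\gamma)|\le C$.
\end{proof}

\begin{prop}\label{P:Bounded}
If $B_0$ is contact and confined, there is a point $x\in B_0$ for which $R_t(x)$
does not tend to $+\infty$.
\end{prop}

\begin{proof}
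Let $f$ be the restriction of $\varphi^1$ to $B_0$. It preserves the finite
positive measure $\mu$. With $\beta$ as in Lemma~\ref{L:Class}, put
$g(x)=\int_0^1\beta(X)(\varphi^s(x))\,ds$. By invariance of $\mu$ and
Lemma~\ref{L:Average}, we have $\int g\,\mu=0$.

The sums $\sum_{j<k}g(f^j(x))$ differ from $R_k(x)$ by at most $C$. By
Lemma~\ref{L:Count}(a) they are uniformly bounded below. If they tended to
$+\infty$ for every $x$, Kesten's lemma (Lemma~\ref{L:Kesten} in the appendix)
would give $\int g\,\mu>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{T:Rotation}]
For a Birkhoff section, Lemma~\ref{L:Count}(c) gives $R_t(x)\ge2t/T-C$ at every
point of a confined component. By Proposition~\ref{P:Bounded}, this component is
not contact.
\end{proof}

\section{Hyperbolic boundaries and proofs of Theorems~\ref{T:Anosov}
and~\ref{T:Hyperbolic}}\label{S:Hyperbolic}

In this section we assume that $B$ is a hyperbolic set, and we look for a
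contradiction. We first show that some component of $B$ is contact and confined.
We then use orbits asymptotic to that component to contradict
Proposition~\ref{P:Bounded}.

\subsection{Stable manifolds}
We use the stable manifold theorem in the following form, see
\cite[Chapter~6]{FH}.

\begin{theo}\label{T:Stable}
Let $\Lambda$ be a compact hyperbolic set of a smooth flow on a closed
Riemannian manifold. There are smooth embedded discs $W^s(x)$ and $W^u(x)$,
for $x\in\Lambda$, with the following properties.
\begin{itemize}
\item They are tangent at $x$ to $E^s_x$ and $E^u_x$, and depend continuously on
$x$ in the $C^2$ topology.
\item For some $\lambda>0$, one has
$d(\varphi^t(x),\varphi^t(y))\le Ce^{-\lambda t}$ for all $y\in W^s(x)$ and
$t\ge0$. Conversely, a point whose forward orbit stays sufficiently close to
that of $x$ and is asymptotic to it belongs to $W^s(x)$. The same holds for
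$W^u$ with time reversed.
\item If $x,x'\in\Lambda$ are close enough, then $W^s(x)$ meets
$\varphi^t(W^u(x'))$ for some $|t|\le1$.
\end{itemize}
\end{theo}

The forms $\alpha$ and $d\alpha$ are invariant and bounded. Hence they vanish on
$E^s$ and on $E^u$. It follows that $\xi=E^s\oplus E^u$ along $B$, and that both
summands are Lagrangian, of rank $n$. We write
\[
F^s=F\cap E^s,\qquad F^u=F\cap E^u,\qquad O=\{x\in B\mid\mu_x\neq0\}.
\]
The set $O$ is open in $B$ and invariant, and it is non-empty by
Lemma~\ref{L:Stokes}. The finite invariant measure $|\mu|$ gives positive mass
to each non-empty open subset of $O$. By Poincar\'e recurrence, the points that
are recurrent in both time directions are dense in $O$.

\subsection{Finding a contact component}

\begin{lemma}\label{L:Splitting}
Over $\ov O$, the spaces $F^s$ and $F^u$ form continuous bundles of rank $n-1$,
and $F=F^s\oplus F^u$. In particular $\ov O$ is a hyperbolic set for the
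restriction of the flow to the manifold $B$.
\end{lemma}

\begin{proof}
Let $x\in O$ be recurrent, with $\varphi^{t_j}(x)\to x$ and $t_j\to+\infty$.
Choose a complement $G$ of $F^s_x$ in $F_x$. As $G\cap E^s_x=0$, the unstable
components of the unit vectors of $G$ are bounded away from zero. So the angle
between the vectors of $D\varphi^t(G)$ and $E^u$ tends uniformly to zero. Any
limit of the spaces $D\varphi^{t_j}(G)$ thus lies in $F_x\cap E^u_x$. This gives
$\dim F^u_x\ge\dim G$, and hence $F_x=F^s_x\oplus F^u_x$.

The space $F_x$ is symplectic and the two summands are isotropic, so each has
dimension $n-1$. Passing to limits, we get $\dim F^s_x\ge n-1$ and
$\dim F^u_x\ge n-1$ at every point of $\ov O$. Equality holds, since these
spaces meet trivially inside $F_x$. An intersection of continuous bundles that
has constant rank is continuous.
\end{proof}

We denote by $W^s_B(x)$ and $W^u_B(x)$ the discs given by Theorem~\ref{T:Stable}
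for the hyperbolic set $\ov O$ of the flow on $B$.

\begin{lemma}\label{L:Closed}
The set $O$ is closed. It is therefore a non-empty union of contact components
of $B$.
\end{lemma}

\begin{proof}
Fix a Riemannian metric on $B$. Let $\rho\ge0$ be the density of $|\mu|$ with
respect to the Riemannian measure, and let $j_t$ be the Jacobian of $\varphi^t$
on $B$. The invariance of $\mu$ reads
\[
\rho(x)=\rho(\varphi^t(x))\,j_t(x).
\]
The function $\log j_t(x)$ is the integral, along the orbit of $x$, of the
divergence of $X|_B$. This divergence is Lipschitz. So there is a constant
$C_0$ such that
\[
|\log j_t(y)-\log j_t(x)|\le C_0
\qquad\text{for all $x\in\ov O$, $y\in W^s_B(x)$ and $t\ge0$.}
\]

Suppose that $x\in O$ is recurrent, with $\varphi^{t_i}(x)\to x$ and
$t_i\to+\infty$. For $y\in W^s_B(x)$ we also have $\varphi^{t_i}(y)\to x$. In
the identity
\[
\frac{\rho(y)}{\rho(x)}
=\frac{\rho(\varphi^{t_i}(y))}{\rho(\varphi^{t_i}(x))}
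\cdot\frac{j_{t_i}(y)}{j_{t_i}(x)},
\]
the first factor then tends to $1$. We obtain
\begin{equation}\label{E:Density}
e^{-C_0}\rho(x)\le\rho(y)\le e^{C_0}\rho(x).
\end{equation}
Recurrent points are dense in $\ov O$ and the discs vary continuously. So
\eqref{E:Density} holds for all $x\in\ov O$ and $y\in W^s_B(x)$. Reversing time,
and enlarging $C_0$, we get it for $y\in W^u_B(x)$ as well.

Now let $x\in\ov O$, and take $x'\in O$ close to $x$. There are $y\in W^s_B(x)$
and $|t|\le1$ with $\varphi^{-t}(y)\in W^u_B(x')$. Applying \eqref{E:Density} at
$x'$ gives $\varphi^{-t}(y)\in O$, and so $y\in O$. Applying it at $x$ gives
$\rho(x)>0$.
\end{proof}

Fix a component $B_0\subset O$. By Lemma~\ref{L:Splitting}, its normal bundle is
\[
\nu=\xi/F=(E^s/F^s)\oplus(E^u/F^u),
\]
a sum of two continuous invariant line fields. Thus $B_0$ is confined, with
$L=E^s/F^s$ and $L'=E^u/F^u$. By Proposition~\ref{T:Rotation}, this already
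excludes Birkhoff sections. One more step is needed for unbounded return times.

\subsection{Orbits asymptotic to the boundary}

\begin{lemma}\label{L:Asymptotic}
For every $x\in B_0$, there are a point $y\in M\setminus B$ and a ray $\ell$ of
$L_x$ such that the distance in $\wh M$ between $\wh\varphi^t(y)$ and
$\wh\varphi^t(\ell)$ tends to zero as $t\to+\infty$.
\end{lemma}

\begin{proof}
Let $W^s(x)$ be the stable disc of $x$ in $M$, which has dimension $n$. By the
second item of Theorem~\ref{T:Stable}, its intersection with $B$ coincides near
$x$ with the $(n-1)$-dimensional disc $W^s_B(x)$. Choose
$y\in W^s(x)\setminus B$ close to $x$.

Write $x_t=\varphi^t(x)$ and $y_t=\varphi^t(y)$. For large $t$, the point $y_t$
lies in $W^s(x_t)\setminus B$, and its distance to $x_t$ tends to zero. Join
$W^s_B(x_t)$ to $y_t$ by a shortest geodesic of the disc $W^s(x_t)$. Its length
$\varepsilon_t$ is positive and tends to zero, and it leaves $W^s_B(x_t)$
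orthogonally. The stable discs form a compact family in the $C^2$ topology.
Hence all unit tangent vectors of this geodesic are within $o(1)$ of a unit
vector $w_t\in E^s_{x_t}$ orthogonal to $F^s_{x_t}$.

The image $\ov w_t$ of $w_t$ in $\nu$ spans $L_{x_t}$, and its norm is bounded
below by compactness. In a tubular neighbourhood of $B_0$, the normal coordinate
of $y_t$ is therefore $\varepsilon_t(\ov w_t+o(1))$. This means that the
distance in $\wh M$ from $y_t$ to the pair of rays of $L_{x_t}$ tends to zero.

As $L$ is invariant, these two rays are $\wh\varphi^t(\ell_+(x))$ and
$\wh\varphi^t(\ell_-(x))$. The distance between them is bounded below. By
continuity in $t$, the point $y_t$ is eventually always close to the same one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Hyperbolic}]
The boundary is non-empty by Lemma~\ref{L:Stokes}. Assume that it is hyperbolic,
and let $B_0$ be the contact and confined component found above.

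Take any $x\in B_0$, and let $y$ and $\ell$ be as in Lemma~\ref{L:Asymptotic}.
The two forward orbits are eventually joined by short paths that vary
continuously with time. Since $\omega$ is closed, the difference
$A_t(y)-A_t(\ell)$ stays bounded as $t\to+\infty$. By Lemma~\ref{L:Count}(b), we
get $A_t(\ell)\to+\infty$. By Lemma~\ref{L:Count}(a), the contribution of the
opposite ray is bounded below. So $R_t(x)\to+\infty$ for every $x\in B_0$, which
contradicts Proposition~\ref{P:Bounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Anosov}]
Every compact invariant set of an Anosov flow is hyperbolic. So in dimension at
least $5$ there is no hypersurface of section, by Theorem~\ref{T:Hyperbolic}.

In dimension $3$, an Anosov Reeb flow on a closed connected manifold preserves a
volume form, and is therefore transitive \cite{Ano}. Fried's theorem \cite{Fr83}
states that every transitive Anosov flow on a closed $3$-manifold has a Birkhoff
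section.

Finally, the geodesic flow of a closed negatively curved manifold $N$ is an
Anosov Reeb flow \cite{Ano} on the manifold $\U N$, whose dimension is
$2\dim N-1$.
\end{proof}

\section{Non-positive curvature and proof of
Theorem~\ref{T:Nonpositive}}\label{S:Nonpositive}

Now $M=\U N$, where $N$ has non-positive sectional curvature, and $\alpha$ is
the Liouville form. Let $B_0$ be a contact component of $B$. We prove that it is
confined.

A vector of $\xi_v$ is identified with a Jacobi field $J$ orthogonal to the
geodesic directed by $v$. The linearized flow acts by translating time. Up to a
global sign,
\[
d\alpha(J_1,J_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle .
\]
Consider on $\xi$ the quadratic form $Q(J)=\langle J(0),J'(0)\rangle$. The
Jacobi equation and the curvature assumption give
\begin{equation}\label{E:Monotone}
\frac{d}{dt}\,Q(D\varphi^t(J))
=|J'|^2-\langle \mathrm{R}(J,\dot\gamma)\dot\gamma,J\rangle\ge|J'|^2 ,
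\end{equation}
where $\gamma$ is the geodesic and $\mathrm R$ is the curvature tensor.

Along $B_0$ the bundle $F$ is symplectic. Its symplectic orthogonal
$\Pi\subset\xi$ is thus an invariant symplectic plane bundle, and the projection
$\Pi\to\nu$ is an isomorphism that commutes with the flow.

\begin{lemma}\label{L:Indefinite}
At every point of $B_0$, the restriction of $Q$ to $\Pi$ takes both positive and
negative values.
\end{lemma}

\begin{proof}
For $x\in B_0$, let $Q_t$ be the form $Q\circ D\varphi^t$ on $\Pi_x$. By
\eqref{E:Monotone} it is non-decreasing in $t$.

We first claim that if $Q_0$ is positive semi-definite, then $Q_t$ is positive
definite for every $t>0$. Otherwise there are $t>0$ and a non-zero $J_1\in\Pi_x$
with $Q_t(J_1)=0$. Then $Q_s(J_1)=0$ for $0\le s\le t$, so $J_1'$ vanishes on
$[0,t]$ by \eqref{E:Monotone}. Since $Q_0$ is semi-definite, $J_1$ belongs to
its kernel. For every $J_2\in\Pi_x$ this gives, at time zero,
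\[
0=\langle J_1,J_2'\rangle+\langle J_1',J_2\rangle
=\langle J_1,J_2'\rangle=\pm\,d\alpha(J_1,J_2).
\]
This is impossible because $\Pi_x$ is symplectic, and the claim follows.

Next we show that $Q|_\Pi$ is nowhere positive definite. Let $\delta(x)$ be the
determinant of $Q$ in a symplectic basis of $\Pi_x$. It is a continuous function
of $x$, and $\delta(\varphi^t(x))$ is the determinant of $Q_t$ in such a basis.
The set where $Q|_\Pi$ is positive definite is open. If it is non-empty, it
contains a forward recurrent point $x$, since the flow on $B_0$ preserves the
volume form $\mu$.

At this point $Q_1\ge Q_0>0$. Moreover $Q_1\ne Q_0$: otherwise every
$J\in\Pi_x$ would satisfy $J'(0)=0$, and $\Pi_x$ would be isotropic. Hence
\[
\delta(\varphi^t(x))\ge\delta(\varphi^1(x))>\delta(x)
\qquad\text{for all $t\ge1$,}
\]
which contradicts recurrence.

Together, these two facts show that $Q|_\Pi$ is nowhere positive semi-definite.
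The same argument with time reversed shows that it is nowhere negative
semi-definite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Nonpositive}]
Suppose that a Birkhoff section has a contact boundary component $B_0$. Choose a
metric on $\Pi$. By Lemma~\ref{L:Indefinite}, the form $Q|_\Pi$ has one positive
and one negative eigenvalue at every point. Let $L$ and $L'$ be the
corresponding eigenlines. They are continuous.

For a non-zero $J\in L_x$ and $t\ge0$, we have $Q(D\varphi^t(J))\ge Q(J)>0$. So
$D\varphi^t(J)$ does not lie in $L'$. Thus $B_0$ is confined. As
$\dim\U N\ge5$, this contradicts Proposition~\ref{T:Rotation}.
\end{proof}

\section{Questions}

\noindent\textbf{On the regularity of the boundary.}
Our proofs use the tangent bundle of $B$ and the form $\mu$. On the other hand,
quasi-Fuchsian subgroups produce invariant sets of codimension two for geodesic
flows of hyperbolic $3$-manifolds that are in general not smooth.

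\begin{ques}
Can an Anosov Reeb flow in dimension at least $5$ have a Birkhoff section whose
boundary is only a topological submanifold?
\end{ques}

\noindent\textbf{On weaker forms of hyperbolicity.}
In non-positive curvature we have no substitute for Lemma~\ref{L:Closed}. For
metrics that merely have no conjugate points, the natural replacements of the
form $Q$ are built from the Green bundles, which need not be continuous.

\begin{ques}
If the geodesic flow of a closed Riemannian manifold of dimension at least $3$
has a Birkhoff section, must the metric have conjugate points?
\end{ques}

\section{Appendix: Kesten's lemma}

Kesten proved that the sums of an integrable stationary sequence cannot tend to
infinity more slowly than linearly \cite{Kes}. We need only the following
special case, which has a short proof.

\begin{lemma}\label{L:Kesten}
Let $f$ preserve a non-zero finite measure $m$ on a space $\Omega$, and let $g$
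be a bounded measurable function. Assume that the sums
$s_k=\sum_{j<k}g\circ f^j$ are uniformly bounded below and tend to $+\infty$ at
every point. Then $\int g\,dm>0$.
\end{lemma}

\begin{proof}
The function $a=\inf_{k\ge1}s_k$ is measurable and bounded. Write $a=a^+-a^-$
with $a^\pm=\max(\pm a,0)$. From $s_{k+1}=g+s_k\circ f$ we get
$a=g-a^-\circ f$. Integrating and using the invariance of $m$ gives
\[
\int g\,dm=\int a\,dm+\int a^-\,dm=\int a^+\,dm .
\]

For $x\in\Omega$, let $k\ge0$ be the last index at which $s_k(x)$ is minimal,
with $s_0=0$. The later sums are strictly larger and tend to infinity, so
$a(f^k(x))>0$. Thus the countably many sets $f^{-k}\{a>0\}$ cover $\Omega$. They
all have the same measure, which must therefore be positive. Hence
$\int a^+\,dm>0$.
\end{proof}

\end{document}
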